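\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\makespan}{\textup{\textsc{Unrelated Makespan}}}
\newcommand{\assign}{\textup{\textsc{Bounded Load Assignment}}}
\newcommand{\binpack}{\textup{\textsc{Bin Packing}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\poly}{poly}

\title{Faster Scheduling on Unrelated Machines by Partition Sieving}
\author{Claude}
\date{Autonomous unpublished manuscript}

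\begin{document}
\maketitle

\begin{abstract}
In the \makespan{} problem ($Rm\,\|\,C_{\max}$), $n$ jobs must be distributed
among a fixed number $m$ of machines so that the largest load is as small as
possible. The processing time of a job depends arbitrarily on the machine that
runs it. Dynamic programming over subsets solves the problem in $O^*(2^n)$ time,
and to our knowledge no smaller base was known for any $m\ge 4$. Nederlof,
Pawlewicz, Swennenhuis, and W\k{e}grzycki broke this barrier for identical
machines, with an argument that needs all machines to agree on the job sizes.

We break the barrier for unrelated machines. For every $m$, we give a
deterministic algorithm running in $O^*(2^{(1-\eps_m)n})$ time, where
$\eps_m=\Omega(1/(m^3\log m))$. The input numbers may be arbitrarily large and of
either sign, so the same bound holds for max-min fair allocation among a fixed
number of agents with additive valuations.

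Our starting point is the partition sieving method, which Akmal and Koana
introduced for edge coloring: when the degree of a monomial is prescribed in each
part of a partition, one variable per part comes for free. A scheduling instance
does not prescribe any degrees, and our main contribution is a way to create
them. Either many jobs of one machine can be moved around cheaply, which lets us
prescribe linearly many parities, or the load of that machine is forced to be
almost exactly its capacity, which determines a whole block of variables.
\end{abstract}

\section{Introduction}

Distributing jobs among machines is one of the oldest topics in combinatorial
optimization. In the \makespan{} problem, the input consists of $n$ jobs, $m$
machines, and a nonnegative integer $p_{ij}$ for each job $i$ and machine $j$,
the time that $i$ takes on $j$. Each job must be assigned to one machine. The
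\emph{load} of a machine is the total time of its jobs, and the goal is to
minimize the largest load. The machines are called \emph{unrelated} because
nothing is assumed about how the times of a job on different machines compare.
The problem is \textsf{NP}-hard already for $m=2$. Its approximability has been
studied for fifty years: it has a fully polynomial approximation scheme for each
fixed $m$ \cite{HS76}, and a $2$-approximation in general \cite{LST90}.

This paper concerns exact algorithms for a fixed number of machines. All numbers
are written in binary, and $O^*(\cdot)$ hides factors polynomial in the length of
the input.

There are two classical approaches. Meeting in the middle takes $O^*(m^{n/2})$
time \cite{HS74,LLST13}. Dynamic programming over sets of jobs, in the style of
Held and Karp \cite{HK62}, fills the machines one after another and takes
$O^*(2^n)$ time. The first approach is the faster one only for $m\le 3$.

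More is known when the machines are identical, meaning that $p_{ij}=w_i$ does not
depend on $j$. This is the \binpack{} problem with $m$ bins. Nederlof, Pawlewicz,
Swennenhuis, and W\k{e}grzycki \cite{NPSW23} gave a randomized
$O^*(2^{(1-\sigma_m)n})$ time algorithm for it, where $\sigma_m>0$ depends only
on $m$, and later work improved this dependence \cite{JSS21,Li26}. Their
algorithm exploits the fact that a union of full bins has a known total weight.
If the weights have many distinct subset sums, then few sets have that weight,
and the dynamic program can skip the others. For unrelated machines this
reasoning fails at the first step. Each machine measures its jobs by its own
linear function, so even the exact loads of all machines need not tell us the
value of any useful linear function on a union of their job sets.

The recent subexponential algorithms for satisfiability and for set cover with
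small sets (see \cite{KKN26,CMZ26}) do not appear to help either. Some machine
receives at least $n/m$ jobs, and two machines already suffice to encode
\textsc{Subset Sum}, for which no $2^{o(n)}$ time algorithm is known.

\medskip
\noindent To our knowledge, the earlier algorithms for $m\ge 4$ machines
therefore run in
\begin{itemize}
  \item $O^*(2^n)$ time for unrelated machines, or in
  \item exponentially less time, provided that the machines agree on the job sizes.
\end{itemize}
This leaves the following question.

\begin{center}
\emph{For each fixed $m$, does \makespan{} admit an algorithm that is\\
exponentially faster than $O^*(2^n)$?}
\end{center}

\noindent Our main result shows that it does.

\begin{theorem}
\label{thm:makespan}
For every fixed $m\ge 2$, there is a deterministic algorithm that solves
\makespan{} on $m$ machines in $O^*(2^{(1-\eps_m)n})$ time, where
$\eps_m=\Omega(1/(m^3\log m))$.
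\end{theorem}

We obtain Theorem~\ref{thm:makespan} from an algorithm for a more general
problem, which we call \assign{}. Its input consists of integers $p_{ij}$ and
$T_j$ of arbitrary sign, for $i\in[n]$ and $j\in[m]$. The task is to decide
whether the jobs can be partitioned into sets $S_1,\dots,S_m$, some possibly
empty, such that
\[
  \sum_{i\in S_j}p_{ij}\le T_j\qquad\text{for all } j\in[m].
\]

\begin{theorem}
\label{thm:main}
There is a deterministic algorithm that solves \assign{} with $n$ jobs and
$m\ge 2$ machines in $O^*(4^m\cdot 2^{(1-\eps_m)n})$ time, where
$\eps_m=10^{-8}/(4m^3\log m)$.
\end{theorem}

Here $m$ is part of the input, and the bound improves on $2^n$ by a
superpolynomial factor for all $m\le n^{1/4}/\log n$. We have not tried to
optimize the constant in $\eps_m$. The algorithm uses exponential space.

Allowing negative numbers and different bounds $T_j$ captures further problems.
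In \textsc{Max-Min Allocation}, also known as the Santa Claus problem
\cite{BS06}, indivisible items are divided among agents with additive valuations
so as to maximize the smallest value that an agent receives. In \textsc{Multiple
Knapsack}, items with weights and profits are placed in knapsacks of given
capacities so as to maximize the total profit of the placed items.

\begin{corollary}
\label{cor:apps}
For every fixed $m\ge 2$, there are deterministic algorithms that solve
\textup{\textsc{Max-Min Allocation}} with $n$ items and $m$ agents in
$O^*(2^{(1-\eps_m)n})$ time, and \textup{\textsc{Multiple Knapsack}} with $n$
items and $m$ knapsacks in $O^*(2^{(1-\eps_{m+1})n})$ time. The latter holds even
if the weight of an item depends on the knapsack.
\end{corollary}

\subsection{Our Techniques}

The idea we build on is \emph{partition sieving}, due to Akmal and Koana
\cite{AK25}, who derived it from the odd sieve of Eiben, Koana, and Wahlstr\"om
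\cite{EKW24}. Suppose we are looking for a multilinear monomial in a polynomial
whose variables are split into parts. Suppose also that the polynomial is
\emph{compatible} with the partition, in the sense that all of its monomials have
the same degree $c_i$ in the $i$th part. If $c_i-1$ variables of that part occur
with odd degree, then the degree constraint forces the monomial to be multilinear
there. The last variable of each part thus needs no checking, and the sieve
becomes faster by a factor of two per part.

For edge coloring, Akmal and Koana obtain compatibility from a Pfaffian identity
that fixes the degree at each vertex. Scheduling offers no such identity. We
instead create compatibility from the jobs of a single heavily used machine $j$,
in one of two ways. To choose between them, we round the processing times on $j$
at a suitable scale. At this scale many jobs of $j$ have few distinct subset
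sums, while at the next finer scale many jobs of $j$ lie in \emph{dissociated}
blocks, whose subset sums are all distinct.

Suppose first that, in some solution, machine $j$ has enough spare capacity to
absorb the rounding error. We divide the machines into four groups and search for
the four corresponding sets of jobs. Many jobs of $j$ can be handed to any of the
groups, at the small cost of guessing their rounded sums. We then cut the job set
into $\Theta(n/m)$ parts and use this freedom to prescribe the parity of each
group in almost every part. Parities turn out to be enough for partition sieving,
so we save a factor of $2^{\Omega(n/m)}$.

Suppose now that no solution has this spare capacity. We divide the machines into
two sides and consider the set $X$ of jobs on the side of $j$. Write $X=Y\cup Z$,
where $Z$ consists of the jobs that $j$ takes from one dissociated block. With
the right block, $Y$ lies in an exponentially small down-closed family. So we can
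afford to compute, for every candidate $Y$, the least load $g(Y)$ that an
assignment of $Y$ to this side places on $j$. The key observation is that
$g(Y)$ plus the load of $Z$ must be almost exactly $T_j$, since otherwise we
could reassign $Y$ and obtain a solution with spare capacity. This prescribes the
weighted degree of $Z$. As the block is dissociated, only $O(n)$ choices of $Z$
remain for each $Y$, and the variables in $Z$ come for free. The argument never
compares the processing times of two different machines, which is why it applies
to unrelated machines.

Several ingredients come from earlier work. Rounding at a critical scale,
distinguishing full machines from those with slack, and splitting a machine
between two halves of the job set all appear in the \binpack{} algorithm of
\cite{NPSW23}. Restricting computations to down-closed families follows
\cite{BHKK10,Ned16}. Using many equivalent descriptions of one solution to impose
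extra constraints is the representation method \cite{HJ10}, which Nederlof
\cite{Ned16} brought to partition problems. Dissociated sets are a standard tool,
and Li \cite{Li26} uses them to count subset sums in connection with \binpack{}.

\paragraph*{Organization}
Section~\ref{sec:prelim} fixes notation and collects standard facts.
Section~\ref{sec:sieving} gives the two forms of partition sieving that we use.
Section~\ref{sec:template} sets up the algorithm and handles solutions whose job
counts make them easy to find. Sections~\ref{sec:flexible} and~\ref{sec:rigid}
treat the two cases described above, and Section~\ref{sec:rigid} ends with the
proofs of the main results. Section~\ref{sec:conclusion} lists open problems.
Appendix~\ref{app:related} discusses further related work, and
Appendix~\ref{app:proofs} contains the proofs deferred from
Section~\ref{sec:prelim}.

\section{Preliminaries}
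\label{sec:prelim}

\paragraph*{General Notation}
We write $[a]=\{1,\dots,a\}$. Logarithms are to base two, and $H$ is the binary
entropy function. We write $\binom{a}{\le b}=\sum_{0\le i\le b}\binom ai$, and
use the standard bounds $\binom{a}{\le b}\le(ea/b)^b$ for $1\le b\le a$ and
$\binom{a}{\le\alpha a}\le 2^{H(\alpha)a}$ for $\alpha\le 1/2$. For a function
$v$ on jobs and a set $S$ of jobs, we let $v(S)=\sum_{i\in S}v(i)$.

\paragraph*{Scheduling Notation and Assumptions}
Throughout, we fix an instance of \assign{} with job set $U=[n]$, and write
$p_j(S)=\sum_{i\in S}p_{ij}$. We assume that $n$ is even, adding a job with all
sizes zero if necessary. A \emph{solution} is a partition $(S_1,\dots,S_m)$ of
$U$ with $p_j(S_j)\le T_j$ for all $j$. Given a solution and a set $J\sub[m]$, we
let $S_J=\bigcup_{j\in J}S_j$.

A set $X\sub U$ \emph{fits} on $J\sub[m]$ if it can be partitioned among the
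machines of $J$ so that each $j\in J$ has load at most $T_j$. In particular, only
the empty set fits on $\emptyset$. We say that an algorithm \emph{detects} a
class of solutions if it accepts every instance that has a solution in the class,
and rejects every instance that has no solution at all.

\paragraph*{Down-Closed Families}
A family of subsets of $U$ is \emph{down-closed} if it contains all subsets of
its members. For $B\sub U$ and real $t$, define the down-closed family
\[
  \cD(B,t)=\{X\sub U : |X\cap B|\le |B|/2-t\}.
\]
It can be listed with polynomial overhead per member. For $B\neq\emptyset$ and
$t\ge 0$, Hoeffding's inequality \cite{Hoe63} gives
\begin{equation}
\label{eq:hoeffding}
  |\cD(B,t)|\le 2^{\,n-2t^2/|B|}.
\end{equation}

Given $J\sub[m]$, a machine $j\notin J$, a set $L\sub U$, and an integer
$0\le q\le n$, define
\[
  g^{L,q}_{J,j}(X)=\min\{p_j(S) : S\sub X,\ |S\cap L|\ge q,\
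     X\setminus S\text{ fits on }J\},
\]
where the minimum of the empty set is $\infty$. When $q=0$ the set $L$ plays no
role, and we write $g_{J,j}(X)$.

\begin{lemma}[Load Tables]
\label{lem:tables}
Let $\cD$ be a down-closed family, given as a list. For given $J,j,L,q$, we can
determine which members of $\cD$ fit on $J$, and compute $g^{L,q}_{J,j}$ on
$\cD$, in $O^*(|\cD|)$ time.
\end{lemma}

Taking $\cD=2^U$ recovers the classical $O^*(2^n)$ time algorithm.

\begin{proposition}[Two Machines \cite{HS74}]
\label{prop:two}
Given $X\sub U$ and two machines, we can decide whether $X$ fits on them in
$O^*(2^{|X|/2})$ time.
\end{proposition}

\paragraph*{Subset Sums}
A set $D\sub U$ is \emph{dissociated} for $v\colon U\to\mathbb Z$ if the
$2^{|D|}$ numbers $v(Z)$ with $Z\sub D$ are distinct. The next fact is a short
consequence of the Sauer--Shelah lemma, and we claim no novelty for it.

\begin{lemma}[Few Subset Sums]
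\label{lem:few}
If no $r$-element subset of $L\sub U$ is dissociated for $v$, then the set
$\{v(S):S\sub L\}$ has at most $\binom{n}{\le r}$ elements.
\end{lemma}

\paragraph*{Hashing}
We use pairwise independent hashing in the following form.

\begin{lemma}[Spreading Jobs]
\label{lem:hash}
Let $d\le n$ be a power of two. In polynomial time we can construct a family
$\Phi$ of maps $\varphi\colon U\to[d]$ with the following property. For every
$M\sub U$ with $|M|\ge 40d$, some $\varphi\in\Phi$ satisfies
$|\varphi^{-1}(y)\cap M|\ge 3$ for all but at most $d/32$ values $y\in[d]$.
\end{lemma}

Lemmas~\ref{lem:tables}, \ref{lem:few}, and~\ref{lem:hash} and
Proposition~\ref{prop:two} are proved in Appendix~\ref{app:proofs}.

\section{Sieving With Prescribed Degrees}
\label{sec:sieving}

We first adapt partition sieving \cite{AK25} to explicitly listed set families.
The original method prescribes the exact degree in each part. We prescribe only
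its parity, together with the total degree, because parities are much cheaper to
arrange.

Let $U=U_1\sqcup\dots\sqcup U_d$ be a partition into nonempty parts. We call
families $\cF_1,\dots,\cF_4\sub 2^U$ \emph{compatible} with this partition if
every tuple $(X_1,\dots,X_4)\in\cF_1\times\dots\times\cF_4$ satisfies
\begin{equation}
\label{eq:compatible}
  \sum_{a=1}^4|X_a|=n
  \qquad\text{and}\qquad
  \sum_{a=1}^4|X_a\cap U_y|\equiv|U_y|\pmod 2\quad\text{for all }y\in[d].
\end{equation}

\begin{lemma}[Partition Sieving With Parities]
\label{lem:sieve}
Given families $\cF_1,\dots,\cF_4$ compatible with a partition of $U$ into $d$
nonempty parts, we can decide whether some tuple in
$\cF_1\times\dots\times\cF_4$ is a partition of $U$ in
$O^*(2^{n-d}+\sum_a|\cF_a|)$ time.
\end{lemma}

\begin{proof}
Pick one job $u_y$ from each part $U_y$, and let
$U'=U\setminus\{u_1,\dots,u_d\}$. For a tuple $(X_1,\dots,X_4)$, let $\mu(u)$ be
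the number of its sets that contain the job $u$.

\begin{claim}
\label{claim:odd}
A tuple in $\cF_1\times\dots\times\cF_4$ is a partition of $U$ if and only if
$\mu(u)$ is odd for all $u\in U'$.
\end{claim}

\begin{proof}
The condition is clearly necessary. Conversely, suppose that it holds. The second
part of \eqref{eq:compatible} says that $\sum_{u\in U_y}(\mu(u)-1)$ is even. All
terms with $u\ne u_y$ are even, so $\mu(u_y)$ is odd as well. Hence
$\mu(u)\ge 1$ for every $u\in U$. Since $\sum_u\mu(u)=n$, we get $\mu(u)=1$ for
every $u$.
\end{proof}

For $Y\sub U'$, let $f_a(Y)=\sum_{X\in\cF_a}(-1)^{|X\cap Y|}$. This is the
Walsh--Hadamard transform of the function that counts the members of $\cF_a$ with
a given intersection with $U'$. So all values of $f_a$ can be computed in
$O^*(2^{n-d}+|\cF_a|)$ time. Expanding the product, as in Glynn's formula for the
permanent \cite{Gly10}, gives
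\[
  \sum_{Y\sub U'}(-1)^{|Y|}\prod_{a=1}^4 f_a(Y)
  =\sum_{(X_1,\dots,X_4)}\ \prod_{u\in U'}\bigl(1-(-1)^{\mu(u)}\bigr).
\]
By Claim~\ref{claim:odd}, the right-hand side is $2^{n-d}$ times the number of
tuples that partition $U$. We evaluate the left-hand side and test whether it is
nonzero.
\end{proof}

The principle behind partition sieving also has a weighted form. If every job of
$U_y$ is given weight $(n+1)^y$, then prescribing the weight of a set is the same
as prescribing its size in each part, and the free jobs $u_1,\dots,u_d$ form a
dissociated set. For general weights, any dissociated set can play the role of
these free jobs. We need a version that tolerates rounding. For a machine $j$ and
an integer $k\ge 0$, called the \emph{scale}, let
$v_{j,k}(i)=\lfloor p_{ij}/2^k\rfloor$. For all $S\sub U$ we have
\begin{equation}
\label{eq:rounding}
  2^k v_{j,k}(S)\ \le\ p_j(S)\ \le\ 2^k v_{j,k}(S)+(2^k-1)n.
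\end{equation}

\begin{lemma}[Forced Completion]
\label{lem:forced}
Let $D$ be dissociated for $v_{j,k}$. For every integer $\rho$, at most $3n$ sets
$Z\sub D$ satisfy
\[
  \rho-2^{k+1}n<p_j(Z)\le\rho.
\]
After $O^*(2^{|D|})$ preprocessing time, we can list these sets for any given
$\rho$ in polynomial time.
\end{lemma}

\begin{proof}
By \eqref{eq:rounding}, every such $Z$ satisfies
$\rho/2^k-3n<v_{j,k}(Z)\le\rho/2^k$. This interval contains $3n$ integers, and
each is the value of at most one subset of $D$. We sort the subsets of $D$ by
their values under $v_{j,k}$ in advance. Given $\rho$, we look up the $3n$ values
and test the sets that we find.
\end{proof}

\section{Scheduling Algorithm Template}
\label{sec:template}

We use the parameters
\[
  \gamma=\frac{1}{10m},\qquad
  r=\left\lfloor\frac{10^{-6}\,n}{m\log m}\right\rfloor,\qquad
  N=\binom{n}{\le r}.
\]
If $r<2$, then $\eps_m n<1$, and the classical $O^*(2^n)$ time algorithm already
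proves Theorem~\ref{thm:main}. So from now on we assume $r\ge 2$. This implies
\begin{equation}
\label{eq:params}
  \gamma n\ge 40,\qquad r\le\gamma n,\qquad \gamma^2r/2\ge\eps_m n.
\end{equation}
The function $x\log(en/x)$ is increasing for $0<x\le n$. Evaluating it at
$x=10^{-6}n/(m\log m)$, where $\log(en/x)\le 22+2\log m\le 24\log m$, gives
\begin{equation}
\label{eq:N}
  \log N\le r\log(en/r)\le 24\cdot10^{-6}\,n/m\le\gamma n/4000.
\end{equation}

\subsection{Decomposing the Jobs at Each Scale}

Let $K\ge 0$ be the least integer such that $2^K>|p_{ij}|$ for all $i$ and $j$.
For each machine $j$ and each scale $k\in\{0,\dots,K\}$, we decompose $U$
greedily. As long as the remaining jobs contain an $r$-element set that is
dissociated for $v_{j,k}$, we remove one such set. We call the removed sets the
\emph{$(j,k)$-blocks}, and denote the set of leftover jobs by $L_{j,k}$.

Exhaustive search computes all of these decompositions in
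$O^*(\binom nr 2^r)\le O^*(N^2)$ time, which is negligible by \eqref{eq:N}. We
fix them once and for all. They have two useful properties.
\begin{enumerate}
  \item By Lemma~\ref{lem:few}, the function $v_{j,k}$ takes at most $N$ values
  on the subsets of $L_{j,k}$.
  \item We have $L_{j,K}=U$. Indeed, $v_{j,K}$ maps every job to $0$ or $-1$, so
  no set of two or more jobs is dissociated for it.
\end{enumerate}

\begin{definition}[Flexible Solutions]
\label{def:flexible}
A solution is \emph{flexible} if there are a machine $j$ and a scale
$k\in\{0,\dots,K\}$ such that
\[
  |S_j\cap L_{j,k}|\ge\gamma n
  \qquad\text{and}\qquad
  p_j(S_j)\le T_j-(2^k-1)n.
\]
\end{definition}

At scale $k=0$ nothing is rounded, and the second condition holds in every
solution.

\subsection{Splitting One Machine}

Some solutions are easy to find because of their job counts alone. The first case
is when a single machine straddles the middle layer of the dynamic program.

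\begin{lemma}[Straddling Machine]
\label{lem:straddle}
Let $0<\delta<1/2$. In $O^*(2^m\cdot2^{(1-\delta^2)n})$ time we can detect the
solutions for which there is a partition $[m]=J\sqcup\{j\}\sqcup J'$ with
$|S_J|\le(1/2-\delta)n$ and $|S_{J'}|\le(1/2-\delta)n$.
\end{lemma}

\begin{proof}
Arrange the jobs on a cycle, and call a set of $n/2$ consecutive jobs a
\emph{half}. The complement of a half is a half. Let $t=(\delta n-1)/2$.

We try all partitions $J\sqcup\{j\}\sqcup J'$ and all halves $I$. Using
Lemma~\ref{lem:tables}, we compute $g_{J,j}$ on $\cD(U\setminus I,t)$ and
$g_{J',j}$ on $\cD(I,t)$. We accept if there is a set $X$ in the first family,
with $U\setminus X$ in the second, such that
\[
  g_{J,j}(X)+g_{J',j}(U\setminus X)\le T_j.
\]
Any such $X$ yields a solution. If $t\ge 0$, then by \eqref{eq:hoeffding} both
families have size at most $2^{n-4t^2/n}=O(2^{(1-\delta^2)n})$. If $t<0$, then
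$\delta^2n<1$ and this bound is trivial. The running time follows.

Now take a solution as in the statement. Rotating a half $I$ by one position
changes $|S_J\cap I|-|S_J|/2$ by at most one, and rotating it by $n/2$ positions
negates this quantity. So there is a half $I$ such that each of $I$ and
$U\setminus I$ contains at most $(|S_J|+1)/2$ jobs of $S_J$. After exchanging $I$
with its complement if necessary, we also have $|S_{J'}\cap I|\le|S_{J'}|/2$.

Let $X=S_J\cup(S_j\cap I)$. Then $X\setminus I=S_J\setminus I$ and
$(U\setminus X)\cap I=S_{J'}\cap I$, and both of these sets have size at most
$n/4-t$. Hence $X$ and $U\setminus X$ lie in the two families. The two table
entries are at most $p_j(S_j\cap I)$ and $p_j(S_j\setminus I)$ respectively, so
the algorithm accepts.
\end{proof}

Call a machine \emph{heavy} in a solution if it receives more than $0.45n$ jobs.

\begin{lemma}[Heavy Machines]
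\label{lem:heavy}
In $O^*(2^m\cdot 2^{0.9975n})$ time we can detect the solutions that have a heavy
machine.
\end{lemma}

\begin{proof}
Suppose that exactly one machine $j$ is heavy. Place every other machine in a
group of its own. While there are at least three groups, merge the two with the
fewest jobs. A merged group has at most $\frac23\cdot0.55n<0.45n$ jobs. We end
with at most two groups, each having at most $0.45n$ jobs. So
Lemma~\ref{lem:straddle} with $\delta=0.05$ detects the solution.

Otherwise two machines are heavy, and the remaining machines receive fewer than
$0.1n$ jobs in total. We try all pairs of machines and all sets $R\sub U$ with
$|R|\le0.1n$. Lemma~\ref{lem:tables} tells us whether $R$ fits on the machines
outside the pair, and Proposition~\ref{prop:two} tells us whether $U\setminus R$
fits on the pair. This takes $O^*(2^{(H(0.1)+1/2)n})\le O^*(2^{0.97n})$ time.
\end{proof}

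\section{Algorithm for Flexible Solutions}
\label{sec:flexible}

In a flexible solution, many jobs of one machine can be accounted for by their
rounded sums alone. We use these jobs to set up the parities required by
Lemma~\ref{lem:sieve}.

\begin{lemma}[Detecting Flexible Solutions]
\label{lem:flexible}
In $O^*(4^m\cdot2^{n-\gamma n/160})$ time we can detect the flexible solutions
that have no heavy machine.
\end{lemma}

\begin{proof}
Let $d$ be the largest power of two that is at most $\gamma n/40$. It exists by
\eqref{eq:params}. Using \eqref{eq:N} and $\gamma\le1/20$, we have
\begin{equation}
\label{eq:d}
  \gamma n/80<d\le n/800
  \qquad\text{and}\qquad
  N\le2^{d/50}.
\end{equation}
Let $\Phi$ be the family from Lemma~\ref{lem:hash}. The algorithm tries all
combinations of the following choices.
\begin{enumerate}
  \item A machine $j$ and a scale $k\in\{0,\dots,K\}$. Write $v=v_{j,k}$,
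  $L=L_{j,k}$, and $\Sigma=\{v(S):S\sub L\}$.
  \item A partition of $[m]\setminus\{j\}$ into possibly empty sets
  $J_1,\dots,J_4$.
  \item Values $t_1,t_2,t_3\in\Sigma$.
  \item Integers $0\le n_1,\dots,n_4\le0.46n$ with sum $n$.
  \item A map $\varphi\in\Phi$ for which at least $31d/32$ of the parts
  $U_y=\varphi^{-1}(y)$ are nonempty.
  \item Vectors $b_1,b_2,b_3\in\{0,1\}^d$ such that
  $b_1(y)=b_2(y)=b_3(y)=0$ for all but at most $d/32$ indices $y$. We set
  $b_4(y)=(|U_y|+b_1(y)+b_2(y)+b_3(y))\bmod 2$.
\end{enumerate}
For $a\in[4]$, let $\cF_a$ consist of the sets $X\sub U$ such that $|X|=n_a$,
such that $|X\cap U_y|\equiv b_a(y)\pmod2$ for all $y\in[d]$, and such that the
following holds.
\begin{itemize}
  \item If $a\le3$, then there is a set $M\sub X\cap L$ with $v(M)=t_a$ such that
  $X\setminus M$ fits on $J_a$.
  \item If $a=4$, then $g_{J_4,j}(X)\le T_j-(2^k-1)n-2^k(t_1+t_2+t_3)$.
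\end{itemize}
By construction, these four families are compatible with the partition of $U$
into the nonempty parts $U_y$. We apply Lemma~\ref{lem:sieve}, and accept if it
reports a partition of $U$.

\begin{claim}
If the algorithm accepts, then the instance has a solution.
\end{claim}

\begin{proof}
Let $(X_1,\dots,X_4)\in\cF_1\times\dots\times\cF_4$ be a partition of $U$. Let
$M_a\sub X_a$ be the set promised by the definition of $\cF_a$ for $a\le3$, and
let $S\sub X_4$ attain $g_{J_4,j}(X_4)$. Assign $S\cup M_1\cup M_2\cup M_3$ to
machine $j$. The other jobs of each $X_a$ fit on $J_a$. By \eqref{eq:rounding},
the load of $j$ is at most
\[
  p_j(S)+2^k(t_1+t_2+t_3)+(2^k-1)n\le T_j.\qedhere
\]
\end{proof}

\begin{claim}
If some flexible solution has no heavy machine, then the algorithm accepts.
\end{claim}

\begin{proof}
Fix such a solution, and choose $j$ and $k$ as in
Definition~\ref{def:flexible}. Place every machine in a group of its own. While
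there are at least five groups, merge the two with the fewest jobs. A merged
group has at most $0.4n$ jobs. After adding empty groups if necessary, we have
four groups with at most $0.45n$ jobs each. Name them $J_1$, $J_2$, $J_3$, and
$J_4\cup\{j\}$.

We have $|S_j\cap L|\ge\gamma n\ge40d$. Call a part $U_y$ \emph{good} if it
contains at least three jobs of $S_j\cap L$. By Lemma~\ref{lem:hash}, we can
choose $\varphi\in\Phi$ so that all but at most $d/32$ parts are good. Good parts
are nonempty, so the algorithm considers this $\varphi$.

We now build disjoint sets $M_1,M_2,M_3\sub S_j\cap L$. For each good part $U_y$
and each $a\le3$ such that $|S_{J_a}\cap U_y|$ is odd, we put one job of
$S_j\cap L\cap U_y$ into $M_a$. Since the part is good, these jobs can be chosen
distinct. Let $M=M_1\cup M_2\cup M_3$, and define
\[
  X_a=S_{J_a}\cup M_a\quad(a\le3),\qquad X_4=S_{J_4}\cup(S_j\setminus M).
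\]
These four sets partition $U$, and each has size at most $0.45n+d\le0.46n$. For
$a\le3$, the set $X_a$ meets every good part in an even number of jobs. So the
algorithm considers the choice $n_a=|X_a|$ for $a\le 4$, together with
$t_a=v(M_a)$ and $b_a(y)=|X_a\cap U_y|\bmod2$ for $a\le3$.

For this choice, $X_a\in\cF_a$ for $a\le3$. The set $X_4$ has the required
parities because the four sets partition each $U_y$. By \eqref{eq:rounding} and
flexibility,
\[
  g_{J_4,j}(X_4)\le p_j(S_j)-p_j(M)\le T_j-(2^k-1)n-2^k(t_1+t_2+t_3).
\]
Thus $X_4\in\cF_4$, and the algorithm accepts.
\end{proof}

It remains to bound the running time. The set $\Sigma$ has at most $N$ elements,
and can be listed in $O^*(N)$ time by adding the jobs of $L$ one at a time. All
four families lie in $\cD=\cD(U,0.04n)$, which by \eqref{eq:hoeffding} has at
most $2^{n-0.0032n}$ members. Lemma~\ref{lem:tables} provides $g_{J_4,j}$ on
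$\cD$, and tells us which members of $\cD$ fit on each $J_a$.

Fix $a\le3$. For $X\in\cD$ and $t\in\Sigma$, let $Q(X,t)$ be the statement that
some $M\sub X\cap L$ has $v(M)=t$ and leaves a set $X\setminus M$ that fits on
$J_a$. Then $Q(X,t)$ holds if and only if either $t=0$ and $X$ fits on $J_a$, or
there is a job $i\in X\cap L$ such that $t-v(i)\in\Sigma$ and
$Q(X\setminus\{i\},t-v(i))$ holds. Hence the four families can be built in
$O^*(N|\cD|)$ time, which is $O^*(2^{n-d})$ by \eqref{eq:d}. Including the call
to Lemma~\ref{lem:sieve}, each combination of choices takes
$O^*(2^{n-31d/32})$ time.

Items 1, 4, and 5 allow polynomially many choices. Item 2 allows at most $4^m$,
item 3 allows at most $N^3\le2^{0.06d}$, and item 6 allows at most
\[
  \binom{d}{\le d/32}\cdot 8^{d/32}\le2^{(H(1/32)+3/32)d}\le2^{0.3d}.
\]
Since $31/32-0.06-0.3>1/2$, the total time is $O^*(4^m\cdot2^{n-d/2})$. The lemma
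now follows from \eqref{eq:d}.
\end{proof}

\section{Algorithm for the Remaining Solutions}
\label{sec:rigid}

\subsection{Listing One Side of a Solution}

We now turn to instances in which no solution is flexible. This is an assumption
about \emph{all} solutions, and we use it to pin down the load of a machine after
part of a solution has been reassigned optimally.

\begin{lemma}[Short Lists]
\label{lem:lists}
Given $J\sub[m]$ and $j\in J$, in $O^*(2^{n-\gamma^2r/2})$ time we can compute a
family $\cX(J,j)$ with the following properties.
\begin{enumerate}
  \item Every member of $\cX(J,j)$ fits on $J$.
  \item If the instance has no flexible solution, then $S_J\in\cX(J,j)$ for every
  solution with $|S_J|\le(1/2+\gamma)n$ and $|S_j|\ge4\gamma n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L_k=L_{j,k}$. For each $k\in\{0,\dots,K-1\}$, let $g_k$ denote the
function $g^{L,q}_{J\setminus\{j\},j}$ with $L=L_{k+1}$ and
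$q=\lceil\gamma n\rceil$. For each such $k$, we put two kinds of sets into
$\cX(J,j)$.
\begin{description}
  \item[Type 1] All members of $\cD(L_k,\gamma n/2)$ that fit on $J$.
  \item[Type 2] For each $(j,k)$-block $D$ and each $Y\in\cD(D,\gamma r/2)$ with
  $g_k(Y)<\infty$, all sets $Y\cup Z$ such that $Z\sub D\setminus Y$ and
  \begin{equation}
  \label{eq:window}
    T_j-2^{k+1}n<g_k(Y)+p_j(Z)\le T_j.
  \end{equation}
\end{description}

The family $\cD(L_k,\gamma n/2)$ is empty if $L_k=\emptyset$, and otherwise has
at most $2^{n-\gamma^2n/2}$ members by \eqref{eq:hoeffding}. Each family
$\cD(D,\gamma r/2)$ has at most $2^{n-\gamma^2r/2}$ members. We evaluate the
required tables on these families using Lemma~\ref{lem:tables}. For each $Y$, we
list the at most $3n$ sets $Z\sub D$ that satisfy \eqref{eq:window}, using
Lemma~\ref{lem:forced} with $\rho=T_j-g_k(Y)$. There are polynomially many scales
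and blocks, so the running time is as claimed.

Sets of type 1 fit on $J$ by definition. Sets of type 2 fit on $J$ by the upper
bound in \eqref{eq:window}. This proves the first property.

For the second property, assume that no solution is flexible, and take a solution
with $|S_J|\le(1/2+\gamma)n$ and $|S_j|\ge4\gamma n$. Applying
Definition~\ref{def:flexible} at scale $0$ shows that $|S_j\cap L_0|<\gamma n$.
On the other hand, $|S_j\cap L_K|=|S_j|\ge4\gamma n$. So there is a scale
$k\in\{0,\dots,K-1\}$ with
\begin{equation}
\label{eq:critical}
  |S_j\cap L_k|<2\gamma n\le|S_j\cap L_{k+1}|.
\end{equation}

\begin{claim}
\label{claim:bias}
Either $S_J\in\cD(L_k,\gamma n/2)$, or there is a $(j,k)$-block $D$ such that
$S_J\setminus(S_j\cap D)\in\cD(D,\gamma r/2)$.
\end{claim}

\begin{proof}
Let $W=S_J\setminus(S_j\setminus L_k)$. By \eqref{eq:critical}, the set
$S_j\setminus L_k$ has more than $2\gamma n$ jobs, so $|W|\le(1/2-\gamma)n$.

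On each $(j,k)$-block $D$, the set $W$ agrees with $S_J\setminus(S_j\cap D)$. So
if the second alternative fails, then $|W\cap D|>(1-\gamma)r/2$ for every block
$D$. The blocks partition $U\setminus L_k$, and therefore
\[
  |W\setminus L_k|\ \ge\ \frac{(1-\gamma)(n-|L_k|)}{2}
  \ \ge\ \frac{n-|L_k|}{2}-\frac{\gamma n}{2}.
\]
Subtracting this from the bound on $|W|$ gives
$|W\cap L_k|\le|L_k|/2-\gamma n/2$. Since $W$ agrees with $S_J$ on $L_k$, the
first alternative holds.
\end{proof}

In the first case of Claim~\ref{claim:bias}, the set $S_J$ is of type 1. In the
second case, let $Z=S_j\cap D$ and $Y=S_J\setminus Z$. Then
$Y\in\cD(D,\gamma r/2)$ and $Z\sub D\setminus Y$. So the following claim shows
that $S_J=Y\cup Z$ is of type 2.

\begin{claim}
\label{claim:tight}
The sets $Y$ and $Z$ satisfy \eqref{eq:window}.
\end{claim}

\begin{proof}
By \eqref{eq:critical} and \eqref{eq:params}, the set $S_j\setminus Z$ contains
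at least $2\gamma n-r\ge\gamma n$ jobs of $L_{k+1}$. Its complement in $Y$ is
$S_{J\setminus\{j\}}$, which fits on $J\setminus\{j\}$. So $S_j\setminus Z$ is a
candidate in the minimum that defines $g_k(Y)$. This gives
$g_k(Y)+p_j(Z)\le p_j(S_j)\le T_j$.

Suppose that the lower bound in \eqref{eq:window} fails, and let $S\sub Y$ attain
$g_k(Y)$. Assign $S\cup Z$ to machine $j$, fit $Y\setminus S$ on
$J\setminus\{j\}$, and leave the machines outside $J$ unchanged. The result is a
solution in which machine $j$ has at least $\gamma n$ jobs from $L_{k+1}$ and
load at most $T_j-2^{k+1}n$. This solution is flexible at scale $k+1$, contrary
to our assumption.
\end{proof}

In both cases $S_J\in\cX(J,j)$, which proves the second property.
\end{proof}

\subsection{Assembling the Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We compute the decompositions of Section~\ref{sec:template} and run four tests.
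We accept if any of them accepts.
\begin{enumerate}
  \item The algorithm of Lemma~\ref{lem:heavy}.
  \item The algorithm of Lemma~\ref{lem:flexible}.
  \item The algorithm of Lemma~\ref{lem:straddle} with $\delta=\gamma$.
  \item For all $J\sub[m]$, $j\in J$, and $j'\notin J$, compute the families
  $\cX(J,j)$ and $\cX([m]\setminus J,j')$ of Lemma~\ref{lem:lists}. By sorting,
  check whether a member of the first is the complement of a member of the
  second, and accept if so.
\end{enumerate}
No test accepts an instance without a solution. For the last test, this is the
first property in Lemma~\ref{lem:lists}.

Suppose that the instance has a solution. If some solution has a heavy machine,
then test 1 accepts. If no solution has a heavy machine and some solution is
flexible, then test 2 accepts. So we may assume that no solution is flexible.

Fix a solution. Let $j_1$ and $j_2$ be the two machines with the most jobs, where
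$|S_{j_1}|\ge|S_{j_2}|$. In particular, $|S_{j_1}|\ge n/m=10\gamma n$. Distribute
the other machines between two sets $J_1$ and $J_2$, always adding the next
machine to the set that currently has fewer jobs. Then $|S_{J_1}|$ and
$|S_{J_2}|$ differ by at most $|S_{j_2}|$, and they sum to
$n-|S_{j_1}|-|S_{j_2}|$. Hence, for $a\in\{1,2\}$,
\begin{equation}
\label{eq:groups}
  |S_{J_a}|\le\frac{n-|S_{j_1}|}{2}\le(1/2-5\gamma)n.
\end{equation}
Let $X_a=S_{J_a}\cup S_{j_a}$, so that $X_1$ and $X_2$ partition $U$.

Suppose that $|X_a|>(1/2+\gamma)n$ for some $a$. Then the other side has fewer
than $(1/2-\gamma)n$ jobs, and by \eqref{eq:groups} so does $J_a$. Thus test 3
accepts, with $j_a$ as the straddling machine.

Otherwise, both $|X_1|$ and $|X_2|$ lie between $(1/2-\gamma)n$ and
$(1/2+\gamma)n$. Then \eqref{eq:groups} gives $|S_{j_a}|\ge4\gamma n$ for both
values of $a$. By Lemma~\ref{lem:lists}, we have
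$X_a\in\cX(J_a\cup\{j_a\},j_a)$ for both values of $a$, so test 4 accepts.

Each of the four tests runs in $O^*(4^m\cdot2^{n-s})$ time, where $s$ equals
$0.0025n$, $\gamma n/160$, $\gamma^2n$, and $\gamma^2r/2$ respectively. The last
value is the smallest, and it is at least $\eps_mn$ by \eqref{eq:params}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:makespan} and Corollary~\ref{cor:apps}]
In each problem, we find the optimal value by binary search, using polynomially
many calls to Theorem~\ref{thm:main}.

To test whether makespan at most $T$ is possible, set $T_j=T$ for all $j$. To
test whether every agent can receive value at least $T$, let $p_{ij}$ be the
negative of the value of item $i$ to agent $j$, and set $T_j=-T$. For
\textsc{Multiple Knapsack}, the knapsacks are the first $m$ machines, and one
more machine collects the items that are left out. The size of an item on this
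machine is its profit, and the bound of this machine is the sum of all profits
minus the target profit.

An optimal assignment can be recovered by self-reduction, since fixing job $i$ on
machine $j$ amounts to deleting $i$ and subtracting $p_{ij}$ from $T_j$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that makespan minimization on any fixed number of unrelated
machines can be solved exponentially faster than $O^*(2^n)$. Apart from two cases
that are easy because of their job counts, the algorithm proceeds by
\begin{description}
  \item[Step 1] decomposing the jobs, for each machine and scale, into
  dissociated blocks and a remainder with few subset sums,
  \item[Step 2] using jobs from a remainder to prescribe parities and applying
  partition sieving, if some solution is flexible, and
  \item[Step 3] using the forced load of a machine to determine its jobs in one
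  block, if no solution is flexible.
\end{description}

Our savings vanish as $m$ grows. An $O^*((2-\eps)^n)$ time algorithm with $\eps$
independent of $m$ would also settle the corresponding question for \binpack{},
and we do not obtain one. A more modest goal is to improve $\eps_m$. The
bottleneck is step 3, which saves $\Theta(n/(m^3\log m))$ in the exponent, while
step 2 saves $\Omega(n/m)$.

Step 3 relies on each machine having a single inequality, so that one number
$g_k(Y)$ summarizes the best way to assign $Y$. Can the barrier still be broken
when each machine has two linear constraints, or when the load of each machine
must equal $T_j$ exactly? It would also be interesting to know whether our
running time can be achieved in polynomial space, as it can for the edge coloring
algorithms of \cite{AK25}.

\begin{thebibliography}{99}

\bibitem{AK25}
Shyan Akmal and Tomohiro Koana.
\newblock Faster edge coloring by partition sieving.
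\newblock In {\em Proceedings of STACS}, 2025.

\bibitem{BS06}
Nikhil Bansal and Maxim Sviridenko.
\newblock The {S}anta {C}laus problem.
\newblock In {\em Proceedings of STOC}, pages 31--40, 2006.

\bibitem{BHKK10}
Andreas Bj\"orklund, Thore Husfeldt, Petteri Kaski, and Mikko Koivisto.
\newblock Trimmed {M}oebius inversion and graphs of bounded degree.
\newblock {\em Theory of Computing Systems}, 47(3):637--654, 2010.

\bibitem{BHK09}
Andreas Bj\"orklund, Thore Husfeldt, and Mikko Koivisto.
\newblock Set partitioning via inclusion-exclusion.
\newblock {\em SIAM Journal on Computing}, 39(2):546--563, 2009.

\bibitem{BDW26}
Karl Bringmann, Anita D\"urr, and Karol W\k{e}grzycki.
\newblock Tight {(S)ETH}-based lower bounds for pseudopolynomial algorithms for
bin packing and multi-machine scheduling.
\newblock arXiv:2603.12999, 2026.

\bibitem{CMZ26}
Lin Chen, Yuchen Mao, and Guochuan Zhang.
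\newblock Refuting the set cover conjecture via decision sparsification.
\newblock arXiv:2612.05587, 2026.

\bibitem{DDGGW26}
Anubhav Dhar, Anita D\"urr, Ahmed Ghazy, Jakob Greilhuber, and Karol
W\k{e}grzycki.
\newblock Faster exponential algorithms for multi-machine scheduling problems.
\newblock arXiv:2608.12224, 2026.

\bibitem{EKW24}
Eduard Eiben, Tomohiro Koana, and Magnus Wahlstr\"om.
\newblock Determinantal sieving.
\newblock In {\em Proceedings of SODA}, pages 377--423, 2024.

\bibitem{Gly10}
David~G. Glynn.
\newblock The permanent of a square matrix.
\newblock {\em European Journal of Combinatorics}, 31(7):1887--1891, 2010.

\bibitem{HK62}
Michael Held and Richard~M. Karp.
\newblock A dynamic programming approach to sequencing problems.
\newblock {\em Journal of the SIAM}, 10(1):196--210, 1962.

\bibitem{Hoe63}
Wassily Hoeffding.
\newblock Probability inequalities for sums of bounded random variables.
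\newblock {\em Journal of the American Statistical Association},
58(301):13--30, 1963.

\bibitem{HS74}
Ellis Horowitz and Sartaj Sahni.
\newblock Computing partitions with applications to the knapsack problem.
\newblock {\em Journal of the ACM}, 21(2):277--292, 1974.

\bibitem{HS76}
Ellis Horowitz and Sartaj Sahni.
\newblock Exact and approximate algorithms for scheduling nonidentical
processors.
\newblock {\em Journal of the ACM}, 23(2):317--327, 1976.

\bibitem{HJ10}
Nick Howgrave-Graham and Antoine Joux.
\newblock New generic algorithms for hard knapsacks.
\newblock In {\em Proceedings of EUROCRYPT}, pages 235--256, 2010.

\bibitem{JSS21}
Vishesh Jain, Ashwin Sah, and Mehtaab Sawhney.
\newblock Anticoncentration versus the number of subset sums.
\newblock {\em Advances in Combinatorics}, 2021. arXiv:2101.07726.

\bibitem{KKN26}
Tomohiro Koana, Soh Kumabe, and Jesper Nederlof.
\newblock Subexponential-time algorithms for $k$-set cover and {H}amiltonicity
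via containers.
\newblock arXiv:2612.05927, 2026.

\bibitem{LST90}
Jan~Karel Lenstra, David~B. Shmoys, and \'Eva Tardos.
\newblock Approximation algorithms for scheduling unrelated parallel machines.
\newblock {\em Mathematical Programming}, 46:259--271, 1990.

\bibitem{LLST13}
Christophe Lent\'e, Mathieu Liedloff, Ameur Soukhal, and Vincent T'kindt.
\newblock On an extension of the {S}ort \& {S}earch method with application to
scheduling theory.
\newblock {\em Theoretical Computer Science}, 511:13--22, 2013.

\bibitem{Li26}
Jiange Li.
\newblock Multiplicative comparisons of {R}\'enyi entropies for weighted
{B}ernoulli sums.
\newblock arXiv:2609.01529, 2026.

\bibitem{Ned16}
Jesper Nederlof.
\newblock Finding large set covers faster via the representation method.
\newblock In {\em Proceedings of ESA}, 2016. arXiv:1608.03439.

\bibitem{NPSW23}
Jesper Nederlof, Jakub Pawlewicz, C\'eline M.~F. Swennenhuis, and Karol
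W\k{e}grzycki.
\newblock A faster exponential time algorithm for bin packing with a constant
number of bins via additive combinatorics.
\newblock {\em SIAM Journal on Computing}, 52(6), 2023. arXiv:2007.08204.

\bibitem{Pra26}
Kevin Pratt.
\newblock Breaking the $2^n$ barrier for graph $k$-coloring.
\newblock arXiv:2607.27159, 2026.

\bibitem{Sau72}
Norbert Sauer.
\newblock On the density of families of sets.
\newblock {\em Journal of Combinatorial Theory, Series A}, 13(1):145--147, 1972.

\bibitem{She72}
Saharon Shelah.
\newblock A combinatorial problem; stability and order for models and theories in
infinitary languages.
\newblock {\em Pacific Journal of Mathematics}, 41(1):247--261, 1972.

\end{thebibliography}

\appendix

\section{Additional Related Work}
\label{app:related}

\paragraph*{Identical Machines}
The algorithm of \cite{NPSW23} rests on an inequality stating that if one subset
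sum is attained very often, then there are few distinct subset sums. Jain, Sah,
and Sawhney \cite{JSS21} strengthened this inequality, which raised the savings
to $\sigma_m=\widetilde\Omega(m^{-12})$, and Li \cite{Li26} revisited it. Our
Theorem~\ref{thm:main} covers \binpack{} as a special case, but we make no claim
about the best dependence on $m$ for that case. Dhar, D\"urr, Ghazy, Greilhuber,
and W\k{e}grzycki \cite{DDGGW26} study exponential-time algorithms for \binpack{}
and other multi-machine scheduling problems.

\paragraph*{Other Partition Problems}
Inclusion-exclusion solves a wide class of set partition problems in $O^*(2^n)$
time \cite{BHK09}. Nederlof \cite{Ned16} obtained exponential savings for set
covers of linear size. Pratt \cite{Pra26}, and independently Zamir (see
\cite{Pra26}), obtained exponential savings for $k$-coloring for each fixed $k$.
Like our algorithm, Pratt's combines tables for sets of size below $n/2$ with a
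convolution over a reduced universe. For sets of size $o(\sqrt{\log n})$, Koana,
Kumabe, and Nederlof \cite{KKN26} solve set cover in subexponential time.

\paragraph*{Small Numbers}
For nonnegative processing times and bounds at most $T$, dynamic programming over
load vectors takes $T^{O(m)}\poly(n)$ time. This is subexponential for fixed $m$
when $\log T=o(n)$, so our results matter for numbers with $\Omega(n)$ bits. See
\cite{BDW26} for a discussion of pseudopolynomial algorithms for these problems.

\section{Deferred Proofs}
\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:tables}]
Suppose that we know which members of $\cD$ fit on $J$. Distinguishing whether
the minimizing set $S$ is empty shows that $g^{L,q}_{J,j}(X)$ is the minimum of
the following values:
\begin{itemize}
  \item $0$, provided that $q=0$ and $X$ fits on $J$, and
  \item $p_{ij}+g^{L,q'}_{J,j}(X\setminus\{i\})$ for each $i\in X$, where
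  $q'=\max\{0,q-1\}$ if $i\in L$, and $q'=q$ otherwise.
\end{itemize}
Since $\cD$ is down-closed, we can evaluate this recurrence for all $X\in\cD$ and
all $q$ in order of increasing $|X|$, in $O^*(|\cD|)$ time. Moreover, $X$ fits on
$J\cup\{j\}$ if and only if $g_{J,j}(X)\le T_j$. Starting from the empty set of
machines and adding one machine at a time therefore determines which members of
$\cD$ fit on any given $J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Split $X$ into two sets whose sizes differ by at most one. For each of them, list
the pairs of loads produced by all assignments to the two machines. Sort the
second list by first coordinate, and store the minimum second coordinate of each
prefix. For each pair in the first list, one binary search then determines
whether some pair in the second list completes it within both bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
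For each value that $v$ takes on the subsets of $L$, choose the subset $S$ with
this value that minimizes $\sum_{i\in S}2^i$. Let $\mathcal R$ be the family of
chosen sets.

Suppose that $\mathcal R$ shatters a set $D\sub L$, meaning that every subset of
$D$ equals $S\cap D$ for some $S\in\mathcal R$. We claim that $D$ is dissociated.
Otherwise there are distinct $P,Q\sub D$ with $v(P)=v(Q)$, and we may assume that
$\sum_{i\in P}2^i>\sum_{i\in Q}2^i$. Take $S\in\mathcal R$ with $S\cap D=P$. Then
$(S\setminus P)\cup Q$ has the same value under $v$ as $S$, and it contradicts
the choice of $S$.

So $\mathcal R$ shatters no set of size $r$. The Sauer--Shelah lemma
\cite{Sau72,She72} states that a family of subsets of an $\ell$-element set that
shatters no set of size $r$ has at most $\binom{\ell}{\le r-1}$ members. Hence
$|\mathcal R|\le\binom{n}{\le r}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
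Let $q$ be the power of two with $n\le q<2n$. Identify $U$ with a subset of the
field $\mathbb F_q$, and fix a surjective $\mathbb F_2$-linear map $\pi$ from
$\mathbb F_q$ to $\mathbb F_2^{\log d}$, whose range we identify with $[d]$. Let
$\Phi$ consist of the $q^2$ maps $i\mapsto\pi(\alpha i+\beta)$ with
$\alpha,\beta\in\mathbb F_q$.

For a uniformly random pair $(\alpha,\beta)$, the images of the jobs are uniform
and pairwise independent. So for each $y$, the count $|\varphi^{-1}(y)\cap M|$
has mean $\mu=|M|/d\ge40$ and variance at most $\mu$. By Chebyshev's inequality,
the probability that this count is at most $2$ is at most
\[
  \frac{\mu}{(\mu-2)^2}\le\frac{40}{38^2}<\frac1{32}.
\]
Thus the expected number of such values $y$ is less than $d/32$, and some map in
$\Phi$ has the required property.
\end{proof}

\end{document}
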